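\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Homogenization for semilinear hyperbolic systems\\ with constant speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent Keywords: homogenization, semilinear hyperbolic systems, resonance, Young measures, nilmanifolds.

\begin{abstract}
We determine all the weak limits of bounded sequences of solutions to a one-dimensional semilinear hyperbolic system with $N$ constant speeds. This question goes back to Tartar and was answered by M\'etivier and Schochet for $N=3$. For every $N$ we obtain a homogenized system whose solutions give exactly the possible limits, together with a corrector. The fast variable lives on an explicit inverse limit of nilmanifolds that depends only on the speeds. We also compute the smallest nilpotency step that can be used. In particular, scalar polynomial phases determine the limits if and only if $N=3$, or $N=4$ and the cross-ratio of the speeds is transcendental.
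\end{abstract}

\section{Introduction}

The purpose of this article is to find the homogenized form of a semilinear hyperbolic system in one space dimension whose initial data oscillate in an arbitrary way.

Take $N\ge3$ distinct real numbers $c_1,\dots,c_N$, and $N$ waves that travel with these speeds and interact through a nonlinear term,
\begin{equation}\label{system}
\begin{cases}
\partial_tu^n_j+c_j\partial_xu^n_j=F_j(u^n_1,\dots,u^n_N) & \text{in }\Sigma=[0,T]\times\R,\\
u^n_j(0,x)=a^n_j(x), & j=1,\dots,N.
\end{cases}
\end{equation}
Each $u^n_j$ takes values in $\R^d$, so the speeds may have multiplicities. Our standing hypothesis is
$$
{\bf (H)}\qquad
\begin{gathered}
F\text{ is bounded and Lipschitz, and the }a^n_j\text{ are Borel functions}\\
\text{with values in a fixed closed ball }B\subset\R^d\text{ centered at }0.
\end{gathered}
$$
By truncation, this covers every uniformly bounded sequence of solutions of a system with locally Lipschitz $F$. We assume no periodicity and prescribe no scale of oscillation.

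The weak limit of $u^n$ need not solve \eqref{system}, and it is not even determined by the Young measure of the data. The problem is to find what does determine it, and to describe all the limits that occur. Informally, the answer is the following (precise statements are in Section \ref{sect-main}).

\begin{theorem}[Main Theorem}
There is an explicit compact space $Z$, built from nilmanifolds and depending only on the speeds, with the following properties. Along a subsequence, the weak limits of $u^n$ and of all its continuous functions are given by the unique solution of a limit system with fast variable in $Z$, and this solution approximates $u^n$ strongly. Every solution of the limit system comes from a sequence of solutions of \eqref{system}. The nilpotency step of $Z$ cannot be lowered.
\end{theorem}

The optimal step depends on the arithmetic of the speeds. It is $N-2$ when they are algebraic numbers, and $\lfloor\log_2(N-1)\rfloor$ when they are algebraically independent.

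We turn to earlier work. The problem goes back to Tartar \cite{Tar} and to McLaughlin, Papanicolaou and Tartar \cite{MPT}; see the account in \cite{MS0}. With two speeds, compensated compactness gives closed equations for the Young measures. With three speeds, possibly variable, Joly, M\'etivier and Rauch \cite{JMR} solved the nonresonant case. M\'etivier and Schochet \cite{MS0,MS} solved the resonant case, which includes constant speeds, by adding a fast variable in a compact abelian group. Theirs is the closest result to ours, and for $N=3$ we claim nothing new. For larger $N$, nonlinear geometric optics \cite{JMR0} treats data with prescribed phases. Christ \cite{Ch3,Ch4} proved smoothing inequalities for products of three and four waves under nonresonance hypotheses, which constant speeds never satisfy. To our knowledge, the limits for arbitrary data and a general nonlinearity had not been described for any $N\ge4$.

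Our scheme is the one used by Capanna, Nakasato, Pereira and Rossi \cite{CNPR} for a nonlocal equation on an oscillating partition $A_n\cup B_n$. There, too, the weak limit satisfies no closed equation. They keep one unknown for each part of the partition, and they pass to the limit in products because the oscillating factors depend on different variables. The unknowns of the limit system then give a corrector. Here we keep one unknown for each initial value, and the factors depend on the variables $x-c_jt$. Any two of these variables are independent, but no three are. The main work is to construct a label $\theta_n(x-c_jt)\in Z$ such that, once the labels are given, all $N$ factors behave as functions of independent variables.

Two theorems of higher order Fourier analysis are used without proof: the inverse theorem of Green, Tao and Ziegler \cite{GTZ} and the equidistribution theorem of Green and Tao \cite{GT}. Combining them as a regularity lemma and a counting lemma is an idea from \cite{GT2}, and the use of projections in an ultrapower follows \cite{Sz}. For integer speeds the groups that describe the resonances are those of Leibman \cite{Le}. Treating such groups through their Lie algebras is close to the work of Altman \cite{Al}. Related results for flows are in \cite{Zi}, and our formula for the optimal step is reminiscent of the true complexity of Gowers and Wolf \cite{GW}. We do not treat variable speeds, and we obtain no rates of convergence.

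Section \ref{sect-main} contains the statements. Section \ref{sect-alg} studies the space $Z$. In Section \ref{sect-direct} we pass to the limit in \eqref{system}, and in Section \ref{sect-conv} we prove the converse and the optimality of the step.

\section{Statements of the main results}\label{sect-main}

We write
$$
\varphi_j(t,x)=x-c_jt,\qquad s=N-2,\qquad \K=\Q(c_1,\dots,c_N).
$$
All tensor products are over $\Q$. Transport equations are understood in integral form along the characteristics.

\subsection{The direct problem}

{\bf The fast variable.} For $r\ge1$ consider the following linear system for $b_1,\dots,b_N$ in the commutative ring $\K^{\otimes r}$:
\begin{equation}\label{rho}
\sum_{j=1}^N b_j\,\big(c_j^{\epsilon_1}\otimes\cdots\otimes c_j^{\epsilon_r}\big)=0\qquad\text{for all }\epsilon\in\{0,1\}^r.
\end{equation}
Let $\rho$ be the largest $r$ for which it has a nonzero solution. By Proposition \ref{values} below, $1\le\rho\le s$.

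Fix a $\K$-vector space $V$ of countably infinite dimension, and a basis $v_1,v_2,\dots$ of $V$ over $\Q$. Let $\g_m$ be the free nilpotent Lie algebra of step $\rho$ over $\Q$ with generators $X_{\alpha,k}$, $1\le\alpha\le m$, $1\le k\le s$. Let $G_m$ be the corresponding simply connected real Lie group, and $\Gamma_m$ the lattice generated by the elements $\exp(m!X_{\alpha,k})$. Sending the $X_{m+1,k}$ to zero maps $G_{m+1}/\Gamma_{m+1}$ onto $G_m/\Gamma_m$. We set
$$
Z=\varprojlim G_m/\Gamma_m .
$$
This is a compact metrizable space, and the Haar probabilities define a measure $dz$ on it.

Let $\h_m\subset\g_m^N$ be the Lie algebra generated by the vectors
\begin{equation}\label{gens}
\Big(\sum_{\alpha\le m}\ell(c_j^qv_\alpha)\,X_{\alpha,k}\Big)_{j=1,\dots,N},\qquad 1\le k\le s,\quad 0\le q\le k,\quad \ell\in\operatorname{Hom}_\Q(V,\Q).
\end{equation}
The orbit of the base point of $(G_m/\Gamma_m)^N$ under the associated connected group is compact and carries a unique invariant probability. These measures define a probability $\sigma$ on $Z^N$, which encodes the resonances. By Lemma \ref{fibres}, its conditional measures $\sigma_j^z$ given $z_j=z$ can be chosen to depend continuously on $z$.

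A \emph{system of scales} is a sequence of $\K$-linear maps $\lambda_n:V\to\R$ such that $|\lambda_n(v)|\to\infty$ for every $v\neq0$. For instance, $\lambda_n$ may send a $\K$-basis to $n,n^2,n^3,\dots$. It defines maps $\theta_n:\R\to Z$ by
$$
\theta_n(y)=\Big(\exp\Big(\sum_{\alpha\le m}\sum_{k\le s}\lambda_n(v_\alpha)\,y^kX_{\alpha,k}\Big)\Gamma_m\Big)_{m\ge1}.
$$

{\bf The limit data.} Put $\Omega=Z\times B$. A \emph{pattern} is a Borel family $\mu=(\mu_{y,z})$, $(y,z)\in\R\times Z$, of probabilities on $B$. For $h\in C_c(\R\times\Omega)$ we write
$$
\bar h(y,z)=\int_Bh(y,z,a)\,\mu_{y,z}(da).
$$
The strength with which a function $f$ can interact with other waves is measured by
$$
\|f\|_*=\sup\frac1T\Big|\int_0^\tau\!\!\int_\R f(\varphi_j)\prod_{i\ne j}g_i(\varphi_i)\,dx\,dt\Big|.
$$
The supremum is over $j$, over $\tau\in[0,T]$, and over real Borel functions with $|g_i|\le1$. Clearly $|\int f|\le\|f\|_*\le\|f\|_{L^1}$. We say that a sequence $a^n:\R\to B$ \emph{has the pattern $\mu$}, for a given system of scales, if
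\begin{equation}\label{pattern}
\limsup_{n\to\infty}\|h(\cdot,\theta_n,a^n)\|_*\le\|\bar h\|_{L^1(\R\times Z)}\qquad\text{for all }h\in C_c(\R\times\Omega).
\end{equation}
Apply this to $h-\Phi$, with $\Phi\in C_c(\R\times Z)$ close to $\bar h$. Since $\theta_n$ is equidistributed (Lemma \ref{equi}), we get
\begin{equation}\label{young}
\int_\R h(y,\theta_n(y),a^n(y))\,dy\to\int_\R\int_Z\bar h\,dz\,dy .
\end{equation}
So $\mu$ is a multiscale Young measure of $a^n$, and \eqref{pattern} adds that the oscillations it does not see cannot resonate.

\begin{theorem}\label{compact}
Given finitely many sequences of Borel functions from $\R$ to $B$, there are a subsequence and a system of scales for which each of them has a pattern.
\end{theorem}

{\bf The limit system.} Given patterns $\mu^1,\dots,\mu^N$ and $\omega=(z,a)\in\Omega$, define probabilities on $\Omega^N$ by
$$
\nu_{t,x}=\sigma(d\mathbf z)\prod_{i}\mu^i_{x-c_it,z_i}(da_i),\qquad
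\nu^{j,\omega}_{t,x}=\sigma^z_j(d\mathbf z)\,\delta_a(da_j)\prod_{i\ne j}\mu^i_{x-c_it,z_i}(da_i).
$$
The unknowns are functions $U_j:\Sigma\times\Omega\to\R^d$. Writing $\mathbf U(t,x,\omega_1,\dots,\omega_N)=(U_i(t,x,\omega_i))_{i\le N}$, the limit system is
\begin{equation}\label{limit}
\begin{cases}
\displaystyle(\partial_t+c_j\partial_x)U_j(t,x,\omega)=\int_{\Omega^N}F_j(\mathbf U(t,x,\cdot))\,d\nu^{j,\omega}_{t,x},\\[6pt]
U_j(0,x,z,a)=a .
\end{cases}
\end{equation}

\begin{theorem}\label{homog}
For any patterns $\mu^1,\dots,\mu^N$, the system \eqref{limit} has a unique bounded continuous solution. If, for one system of scales, each $a^n_j$ has the pattern $\mu^j$, then for every continuous $\Theta:(\R^d)^N\to\R$,
\begin{equation}\label{weak}
\Theta(u^n)\rightharpoonup\int_{\Omega^N}\Theta(\mathbf U(t,x,\cdot))\,d\nu_{t,x}\qquad\text{weakly-* in }L^\infty(\Sigma).
\end{equation}
\end{theorem}

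The same solution provides a corrector. Let
$$
w^n_j(t,x)=U_j\big(t,x,\theta_n(x-c_jt),a^n_j(x-c_jt)\big).
$$

\begin{theorem}\label{corrector}
If each $a^n_j$ has the pattern $\mu^j$, then $u^n(t,\cdot)-w^n(t,\cdot)\to0$ in $L^1_{\rm loc}(\R)$ for every $t\in[0,T]$.
\end{theorem}

Suppose that $a^n_j$ takes two values, on complementary sets $A_n$ and $B_n$. Then $U_j$ is a pair of unknowns, and $w^n_j$ selects one of them according to whether $x-c_jt$ lies in $A_n$ or in $B_n$. This is the form of the corrector in \cite{CNPR}.

\subsection{The converse problem}

The patterns are subject to no constraint.

\begin{theorem}\label{realize}
For every system of scales and every pattern $\mu$, there is a sequence of continuous functions $a^n:\R\to B$ that has the pattern $\mu$.
\end{theorem}

Together, Theorems \ref{compact}, \ref{homog} and \ref{realize} answer the question of the introduction.

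\begin{cor}
A family of probabilities indexed by $(t,x)\in\Sigma$ is the Young measure of a sequence of solutions of \eqref{system} with data in $B$ if and only if, for some patterns $\mu^1,\dots,\mu^N$, it is almost everywhere the image of $\nu_{t,x}$ under $\mathbf U(t,x,\cdot)$.
\end{cor}

It remains to see whether a simpler space would do. Call two sequences of data $a^n,\tilde a^n:\R\to B^N$ \emph{$r$-equivalent} if
\begin{equation}\label{requiv}
\int_\R\Big(h\big(y,e^{Q_n(y)}\Gamma,a^n(y)\big)-h\big(y,e^{Q_n(y)}\Gamma,\tilde a^n(y)\big)\Big)dy\to0
\end{equation}
for every nilmanifold $G/\Gamma$ of step at most $r$, every continuous compactly supported $h$, and every sequence of polynomials $Q_n$ of bounded degree with values in the Lie algebra of $G$ and $Q_n(0)=0$. For $r=0$ this compares the usual Young measures. For $r=1$ it compares the profiles with respect to all finite families of scalar polynomial phases, at all scales.

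\begin{theorem}\label{sharp}
{\rm (a)} If $a^n$ and $\tilde a^n$ are $\rho$-equivalent, then the corresponding solutions satisfy $\Theta(u^n)-\Theta(\tilde u^n)\rightharpoonup0$, for every $F$ and every continuous $\Theta$.

{\rm (b)} Already for $d=1$, there are a nonlinearity $F$ and $(\rho-1)$-equivalent data such that no subsequence of $u^n-\tilde u^n$ converges weakly to zero.
\end{theorem}

\begin{prop}\label{values}
We have $\lfloor\log_2(N-1)\rfloor\le\rho\le N-2$. The upper bound is attained when the speeds are algebraic, and the lower bound when they are algebraically independent. If $N=4$, then $\rho=2$ when the cross-ratio
$$
\kappa=\frac{(c_1-c_3)(c_2-c_4)}{(c_1-c_4)(c_2-c_3)}
$$
is algebraic, and $\rho=1$ when it is transcendental.
\end{prop}

\begin{cor}
The implication ``$1$-equivalent data give the same weak limits'' holds for every $F$ if and only if $N=3$, or $N=4$ and $\kappa$ is transcendental.
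\end{cor}

Notice that smooth phases with $\sum_jp_j(\varphi_j)=0$ are polynomials of degree at most $s$, as one sees by applying $\prod_{i\ne j}(\partial_t+c_i\partial_x)$. Thus, in all the remaining cases, there are resonances that no resonant scalar phase detects.

\section{The algebraic model}\label{sect-alg}

In a nilmanifold $G/\Gamma$, the group $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice, that is, a discrete cocompact subgroup. We denote by $\g$ the $\Q$-span of $\log\Gamma$, which is a rational form of the Lie algebra of $G$. Its lower central series is $\gamma_1\g=\g$, $\gamma_{r+1}\g=[\g,\gamma_r\g]$.

We use the following facts of Malcev, see \cite[Chapter II]{Ra}. Every element of $\exp\g$ has a power in $\Gamma$. If $\h\subset\g$ is a subalgebra and $H=\exp(\h\otimes\R)$, then $H\Gamma/\Gamma$ is a compact submanifold with a unique $H$-invariant probability $\sigma_\h$. If $\h$ is an ideal, then $G/H\Gamma$ is a nilmanifold. A discrete subgroup whose logarithms span the Lie algebra is a lattice.

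\subsection{Equidistribution}

Let $W$ be a $\K$-vector space with $\K$-linear maps $\lambda_n:W\to\R$ such that $|\lambda_n(w)|\to\infty$ for $w\ne0$. Here the limit may be the ordinary one or the limit along a free ultrafilter.

A \emph{formal phase} is an element $P\in W[y_1,\dots,y_e]\otimes\g$ with $P(0)=0$. We set
$$
\theta^P_n(y)=\exp(\lambda_nP(y))\,\Gamma .
$$
Let $\langle P\rangle$ be the smallest subalgebra $\h\subset\g$ with $P\in W[y_1,\dots,y_e]\otimes\h$. It is generated by the vectors $(\ell\otimes1)A$, where $A\in W\otimes\g$ is a coefficient of $P$ and $\ell\in\operatorname{Hom}_\Q(W,\Q)$. It does not change under an invertible $\K$-linear change of the variables. We call $P$ \emph{full} if $\langle P\rangle=\g$.

\begin{lemma}\label{equi}
For every $\Phi\in C_c(\R^e\times G/\Gamma)$, the functions $\Phi(y,\theta^P_n(y))$ converge weakly-* in $L^\infty(\R^e)$ to $\int\Phi(y,\cdot)\,d\sigma_{\langle P\rangle}$.
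\end{lemma}

\begin{proof}
Replacing $\g$ by $\langle P\rangle$, we may assume that $P$ is full. By the Stone--Weierstrass theorem it suffices to treat a function $\Phi\in C(G/\Gamma)$ of mean zero, tested against $\psi\in C_c(\R^e)$. Only a countable $\Q$-subspace of $W$ is involved. Hence any limit along an ultrafilter is also attained along a subsequence on which the nonzero elements of that subspace diverge, and it suffices to treat ordinary limits.

We use this consequence of \cite[Theorem 2.9]{GT}, applied with the filtration $\gamma_{\lceil i/D\rceil}\g$. Given $\Phi$, $D$ and $\delta>0$, there are a constant $C$ and a finite set of nonzero Lie algebra homomorphisms $\chi:\g\to\Q$ with the following property. If $Q:\R\to\g\otimes\R$ is a polynomial of degree at most $D$ and $|M^{-1}\sum_{k=1}^M\Phi(e^{Q(k)}\Gamma)|>\delta$, then one of these $\chi$ satisfies $M\operatorname{dist}(\chi Q(1)-\chi Q(0),\Z)\le C$. Applying this to $Q(\cdot/M)$ and letting $M\to\infty$, we find that
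\begin{equation}\label{GTc}
\Big|\int_0^1\Phi(e^{Q(\tau)}\Gamma)\,d\tau\Big|>\delta\quad\Longrightarrow\quad|(\chi Q)'(0)|\le C\ \text{ for one of these }\chi .
\end{equation}

Since $P$ is full, $\chi P\ne0$ for every nonzero homomorphism $\chi$. So the norms of the real polynomials $\lambda_n\chi P$ tend to infinity. From any subsequence we can extract another along which, for all $\chi$, the normalized polynomials converge to limits $q_\chi$. These are nonzero and vanish at $0$, so they are nonconstant. Choose a direction $v$ with $\partial_vq_\chi\not\equiv0$ for all $\chi$. For almost every $y$ we then have $|\partial_v\lambda_n\chi P(y)|\to\infty$ for all $\chi$. By \eqref{GTc} and dominated convergence,
$$
\int\psi(y)\int_0^1\Phi(\theta_n^P(y+\varepsilon\tau v))\,d\tau\,dy\to0\qquad\text{for every }\varepsilon>0 .
$$
As $\varepsilon\to0$, the left side tends to $\int\psi\,\Phi(\theta^P_n)\,dy$, uniformly in $n$.
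\end{proof}

For a formal phase $P=\sum_ky^kA_k$ in one variable, let $P^c(t,x)=(P(x-c_jt))_{j\le N}$. This is a formal phase in $\g^N$, and $\langle P^c\rangle$ is generated by the vectors
\begin{equation}\label{gens2}
\big((\ell\otimes1)(c_j^qA_k)\big)_{j\le N},\qquad0\le q\le k,\quad\ell\in\operatorname{Hom}_\Q(W,\Q).
\end{equation}
The components of $\theta_n$ come from the full phases $P_m=\sum y^kv_\alpha\otimes X_{\alpha,k}$, and $\langle P_m^c\rangle=\h_m$ by \eqref{gens}. In particular, $\theta_n$ is equidistributed for $dz$.

\subsection{Averages along characteristics}

We write $\boldsymbol\theta_n(t,x)=(\theta_n(\varphi_i))_{i\le N}$ and
$$
I_jf(t,x)=\int_0^tf(\tau,x-c_j(t-\tau))\,d\tau .
$$
Any further arguments of $f$ are kept fixed in $I_jf$.

\begin{lemma}\label{fibres}
The measures $\sigma_{\h_m}$ define a probability $\sigma$ on $Z^N$. For each $j$ there is a weakly continuous family of probabilities $\sigma_j^z$, concentrated on $\{z_j=z\}$, with $\sigma=\int\sigma^z_j\,dz$. For every $z$ and every $i\ne j$, the $i$-th marginal of $\sigma_j^z$ is $dz$.

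Moreover, for any system of scales and $\Psi\in C_c(\Sigma\times Z^N)$, we have $\Psi(\cdot,\boldsymbol\theta_n)\rightharpoonup\int\Psi\,d\sigma$ and, for every $t$,
\begin{equation}\label{along}
I_j\Big(\Psi(\cdot,\boldsymbol\theta_n)-\int\Psi\,d\sigma_j^{\theta_n(\varphi_j)}\Big)(t,\cdot)\to0\qquad\text{in }L^2(\R).
\end{equation}
\end{lemma}

\begin{proof}
We work first at level $m$ and drop this index. In the variables $y=\varphi_j$ and $t$, we have $P^c=(P(y+(c_j-c_i)t))_i$. The monomials without $t$ generate the diagonal $\Delta\g\subset\g^N$. The other monomials give a set $E$ of generators whose $j$-th component is zero. Let $\h^j$ be the smallest subalgebra that contains $E$ and is normalized by $\Delta\g$. Then
$$
\h=\Delta\g\ltimes\h^j ,
$$
and $\h^j$ is the kernel of the $j$-th projection of $\h$. For $i\neq j$, the $i$-th components of the elements of $E$ include nonzero multiples of $\sum_\alpha\ell((c_j-c_i)v_\alpha)X_{\alpha,k}$. Here $\ell((c_j-c_i)\,\cdot)$ is an arbitrary functional. Hence the $i$-th projection maps $\h^j$ onto $\g$.

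For $z=g\Gamma$, let $\sigma^z_j$ be the translate of $\sigma_{\h^j}$ by $(g,\dots,g)$. The diagonal of $\Gamma$ normalizes both $H^j$ and $\Gamma^N$, so it preserves $\sigma_{\h^j}$. Thus $\sigma_j^z$ is well defined and continuous in $z$. It is $H^j$-invariant, so its $i$-th marginal is $G$-invariant. The measure $\int\sigma_j^z\,dz$ lives on the orbit of $H$ and is invariant under $H^j$ and the diagonal of $G$. Therefore it equals $\sigma_\h$.

The map from level $m+1$ to level $m$ sends $\h_{m+1}$ onto $\h_m$ and $\h^j_{m+1}$ onto $\h_m^j$. So all these measures pass to the inverse limit. For the convergences we may assume, by uniform approximation, that $\Psi$ depends on one level only. The weak convergence is then Lemma \ref{equi}.

To prove \eqref{along}, subtract $\int\Psi\,d\sigma_j^{z_j}$ from $\Psi$, so that $\int\Psi\,d\sigma^z_j=0$ for all $z$. The square of the $L^2$ norm is an integral in $(y,\tau,\tau')$ along the formal phase
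$$
\big((P(y+(c_j-c_i)\tau))_i,\ (P(y+(c_j-c_i)\tau'))_i\big).
$$
Its algebra is generated by the diagonal of $\g^{2N}$, by $E\times\{0\}$ and by $\{0\}\times E$. Hence it is $\Delta\g\ltimes(\h^j\oplus\h^j)$. As above, the invariant measure is $\int\sigma^z_j\otimes\sigma_j^z\,dz$. By Lemma \ref{equi} the integral tends to zero.
\end{proof}

\subsection{The step}

The next lemma shows that commutators of length greater than $\rho$ take no part in resonances.

\begin{lemma}\label{step}
If $P$ is a full formal phase in one variable, then $(\gamma_{\rho+1}\g)^N\subset\langle P^c\rangle$.
\end{lemma}

\begin{proof}
By nilpotency, it suffices to show that for every $r>\rho$ the space $\gamma_r\langle P^c\rangle$ maps onto $(\gamma_r\g/\gamma_{r+1}\g)^N$. Let $(\xi_1,\dots,\xi_N)$ be a functional that vanishes on the image. Write $A_k=\sum_\alpha w_\alpha\otimes Y_{\alpha,k}$, with the $w_\alpha\in W$ independent over $\Q$. The $Y_{\alpha,k}$ generate $\g$. Fix $k_1,\dots,k_r\ge1$ and put
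$$
\beta_j=\sum_{\alpha_1,\dots,\alpha_r}\xi_j\big([Y_{\alpha_1,k_1},[\dots,Y_{\alpha_r,k_r}]]\big)\,w_{\alpha_1}\otimes\cdots\otimes w_{\alpha_r}\in W^{\otimes r}.
$$
Evaluate the functional on a bracket of $r$ vectors \eqref{gens2}, with parameters $(k_l,\ell_l)$ and $q=\epsilon_l\in\{0,1\}$. This shows that every $\ell_1\otimes\cdots\otimes\ell_r$ annihilates
$$
\sum_j(c_j^{\epsilon_1}\otimes\cdots\otimes c_j^{\epsilon_r})\,\beta_j ,
$$
so this sum is zero. Now $W^{\otimes r}$ is a free module over $\K^{\otimes r}$, and each coordinate of $(\beta_j)_j$ in a basis solves \eqref{rho}. Since $r>\rho$, all the $\beta_j$ vanish. Thus $\xi_j$ vanishes on all brackets of $r$ generators, and $\xi_j=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{values}]
We use McCoy's theorem \cite{Mc} on homogeneous linear systems over a nonzero commutative ring. There is a nonzero solution if the unknowns outnumber the equations. For a square system, there is one exactly when the determinant annihilates a nonzero element. The first fact gives $\rho\ge r$ whenever $2^r<N$, which is the lower bound.

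A solution of \eqref{rho} satisfies $\sum_ib_i\,\big(q_1(c_i)\otimes\cdots\otimes q_r(c_i)\big)=0$ for all affine functions $q_l$ with coefficients in $\K$. If $r\ge N-1$, fix $j$ and let the $q_l$ run through the functions $c\mapsto c-c_i$, $i\ne j$, completed by $1$'s. We find that $b_j$ times a unit is zero. Hence $\rho\le N-2$.

If the speeds are algebraic, $\K^{\otimes s}$ is a finite product of fields, and the multiplication map to $\K$ is the projection on one of them. In that factor \eqref{rho} becomes $\sum_jb_jc_j^q=0$ for $0\le q\le N-2$, which has a nonzero solution.

If the speeds are algebraically independent, $\K^{\otimes r}$ is a localization of the polynomial ring in the $rN$ copies $c_j^{(l)}$ of the speeds, so it is a domain. When $N\le2^r$, specialize the points $(c_j^{(l)})_{l\le r}$ to distinct elements of $\{0,1\}^r$. The matrix of \eqref{rho} then has rank $N$. So one of its $N\times N$ minors is a nonzero polynomial, and \eqref{rho} has only the zero solution.

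Finally, let $N=4$ and $r=2$. Write $c_j$ for $c_j\otimes1$ and $c_j'$ for $1\otimes c_j$. The determinant with rows $(1,c_j,c_j',c_jc_j')$ is
$$
(c_1-c_3)(c_2-c_4)(c'_1-c'_4)(c'_2-c'_3)-(c_1-c_4)(c_2-c_3)(c'_1-c'_3)(c'_2-c'_4),
$$
which is a unit times $\kappa\otimes1-1\otimes\kappa$. If $\kappa$ is algebraic, this element is killed by the multiplication map. It is then a non-unit of the finite-dimensional algebra $\Q(\kappa)^{\otimes2}$, so it annihilates a nonzero element. If $\kappa$ is transcendental, it is a nonzero element of the domain $\Q(\kappa)^{\otimes2}$, over which $\K^{\otimes2}$ is free, so it annihilates only zero.
\end{proof}

\section{The direct problem}\label{sect-direct}

Fix a free ultrafilter $\U$ on $\mathbb N$. Let $\mathcal B\subset\R^{\mathbb N}$ be the ring of sequences with a finite limit along $\U$. Choose a $\K$-linear complement $W$ of $\mathcal B$ that contains the sequences $(n^l)_n$, $l\ge1$, and put $\lambda_n(w)=w_n$. Then $\lim_\U|\lambda_n(w)|=\infty$ for $w\ne0$, so Lemma \ref{equi} applies along $\U$. We first show that, up to a slow factor, every polynomial phase is a formal one.

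\begin{lemma}\label{normal}
Let $\g$ have step at most $r$, and let $Q_n:\R\to\g\otimes\R$ be polynomials of degree at most $D$ with $Q_n(0)=0$. Then
$$
\exp Q_n=\exp(E_n)\exp(\lambda_nP),
$$
where $P$ is a formal phase of degree at most $Dr$ and the polynomials $E_n$ converge along $\U$, locally uniformly.
\end{lemma}

\begin{proof}
We work in the Lie algebra $\bigoplus_{k\ge1}y^k\,\R^{\mathbb N}\otimes\gamma_{\lceil k/D\rceil}\g$. It contains $Q=(Q_n)$, its elements have degree at most $Dr$, and it is preserved by the splitting $\R^{\mathbb N}=\mathcal B\oplus W$ of the coefficients.

Suppose that $\exp Q=\exp(E)\exp(P+R)$, where $E$ has coefficients in $\mathcal B$, $P$ has coefficients in $W$, and $R$ has values in $\gamma_i\g\otimes\R$. For $i=1$ this holds with $E=P=0$. Split $R=R'+R''$ along $\mathcal B\oplus W$. By the Baker--Campbell--Hausdorff formula,
$$
\exp(P+R)=\exp(R')\exp(P+R''+\tilde R),
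$$
where $\tilde R$ has values in $\gamma_{i+1}\g\otimes\R$. Also $\log(\exp E\exp R')$ has coefficients in $\mathcal B$. This gives the same decomposition for $i+1$. After $r$ steps the remainder is zero.
\end{proof}

\subsection{Sequences that do not resonate}

Call a sequence of functions on $\R$ \emph{tame} if it is uniformly bounded and supported in a fixed compact set. The Gowers norm \cite{Go} of order $N-1=s+1$ is given by
$$
\|f\|_{U^{s+1}}^{2^{s+1}}=\int_{\R^{s+1}}\int_\R\ \prod_{\epsilon\in\{0,1\}^{s+1}}\mathcal C^{|\epsilon|}f(y+\epsilon\cdot k)\,dy\,dk,
$$
where $\mathcal C$ is complex conjugation. The next lemma is the usual generalized von Neumann inequality.

\begin{lemma}\label{vN}
If $(f_n)$ is tame and $\|f_n\|_{U^{s+1}}\to0$, then $\|f_n\|_*\to0$. The same holds along $\U$.
\end{lemma}

\begin{proof}
Fix $j$. The integrands in $\|f_n\|_*$ are supported in a fixed bounded set, and up to a small error only finitely many values of $\tau$ matter. The indicator of a rectangle $[0,\tau]\times[-R,R]$ is an $L^1$ limit of sums of products $\psi(\varphi_i)\psi'(\varphi_{i'})$, with $\psi,\psi'\in C_c(\R)$ and $i,i',j$ distinct. So it suffices to bound $J=\int_{\R^2}f(\varphi_j)\prod_{i\ne j}g_i(\varphi_i)$ by $C\|f\|_{U^{s+1}}$, when $|g_i|\le1$ and all supports lie in a fixed interval.

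For $i\neq j$ take $e_i\in\R^2$ with $\varphi_i(e_i)=0$ and $\varphi_j(e_i)=1$. Translate the variable by $\sum h_ie_i$ and average over $h\in[0,1]^{s+1}$. The factor $g_i$ does not depend on $h_i$, so one Cauchy--Schwarz inequality for each $i$ gives
$$
|J|^{2^{s+1}}\le C\iint\prod_i(1-|k_i|)_+\prod_\epsilon\mathcal C^{|\epsilon|}f(y+\epsilon\cdot k)\,dy\,dk .
$$
The weight is an average of characters of $k$. Each character can be absorbed into modulations of the copies of $f$, and modulations preserve the norm since $s+1\ge2$. The Gowers--Cauchy--Schwarz inequality now bounds the right side by $C\|f\|_{U^{s+1}}^{2^{s+1}}$.
\end{proof}

We next transfer the inverse theorem from the integers to the line. The lifting in the proof is adapted from \cite[Appendix C]{GTZ}.

\begin{lemma}\label{inverse}
Let $(f_n)$ be real and tame, with $\lim_\U\|f_n\|_{U^{s+1}}>0$. Then there are a nilmanifold $\tilde G/\tilde\Gamma$ of step at most $s$, a real function $\Phi\in C(\tilde G/\tilde\Gamma)$, and vectors $Y_n$ in the Lie algebra of $\tilde G$, such that
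$$
\lim_\U\int f_n(y)\,\Phi(e^{yY_n}\tilde\Gamma)\,dy\ne0 .
$$
\end{lemma}

\begin{proof}
{\bf Discretization.} The inverse theorem \cite[Conjecture 1.2 and Theorem 1.3]{GTZ}, known earlier for $s\le2$, says the following. For each $\delta>0$ there are constants $c,C>0$ and finitely many Riemannian nilmanifolds of step at most $s$ with this property. If $|f|\le1$ on an interval $I\subset\Z$ and the normalized Gowers norm of $f$ of order $s+1$ is at least $\delta$, then
$$
\Big|\frac1{|I|}\sum_{k\in I}f(k)\Psi(g^kb\Gamma)\Big|\ge c
$$
for one of these nilmanifolds $G/\Gamma$, some $g,b\in G$, and some $C$-Lipschitz $\Psi$ with $|\Psi|\le1$.

After a normalization and a perturbation tending to zero in $L^1$, we may assume that $f_n$ is continuous, bounded by $1$ and supported in $(-R,R)$. As $M\to\infty$, the discrete norm of $k\mapsto f_n(k/M)$ on $\Z\cap[-RM,RM]$ tends to a fixed multiple of $\|f_n\|_{U^{s+1}}$. Take $M_n$ so large that it is at least half of this limit, and that $f_n$ varies by at most $1/n$ on intervals of length $1/M_n$.

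Along $\U$ the nilmanifold given by the theorem is constant. We may take $b_n$ in a compact set, and then $\Psi_n(b_n\,\cdot)$ converges uniformly along $\U$ to some $\Psi$. With $e^{X_n}=b_n^{-1}g_nb_n$ we obtain
\begin{equation}\label{disc}
\lim_\U\frac1{M_n}\sum_kf_n(k/M_n)\,\Psi(e^{kX_n}\Gamma)\ne0 .
\end{equation}

{\bf Lifting to a flow of bounded speed.} Write $\gamma_k=\gamma_k\g\otimes\R$. Consider the following Lie algebras of polynomials in a variable $\eta$, with the pointwise bracket:
$$
\mathfrak p=\bigoplus_{k\ge1}\eta^k\gamma_k,\qquad\mathfrak q=\bigoplus_{k\ge0}\eta^k\gamma_{k+1}.
$$
Let $\mathcal P$ and $\mathcal Q$ be the corresponding groups of maps from $\R$ to $G$. The subgroups $\mathcal P_\Gamma$ and $\mathcal Q_\Gamma$ of maps sending $\Z$ into $\Gamma$ are discrete. They contain all the maps $\exp(\eta^kX)$ of the respective group with $e^X\in\Gamma$, so they are lattices. In particular, there are $p_n$ in a fixed compact subset of $\mathcal P$ such that $p_n(k)\Gamma=e^{kX_n}\Gamma$ for all $k\in\Z$.

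Let $\tilde G=\mathcal Q\rtimes\R$, with the product $(q,y)(q',y')=(q\,q'(\cdot+y),y+y')$, and let $\tilde\Gamma=\mathcal Q_\Gamma\rtimes\Z$. For $r\ge2$, the $r$-th term of the lower central series of its Lie algebra lies in $\bigoplus_k\eta^k\gamma_{k+r}$. So $\tilde G$ has step at most $s$. The algebra $\mathfrak q$ is an ideal of $\mathfrak p+\mathfrak q$, and translations in $\eta$ act trivially on the quotient. Hence
$$
\phi_n(y)=\big(p_n^{-1}\,p_n(\cdot+y),\,y\big)
$$
belongs to $\tilde G$. It is a one-parameter subgroup, and $\phi_n(y)$ tends to the identity as $y\to0$, uniformly in $n$.

The fibre of $\tilde G/\tilde\Gamma\to\R/\Z$ over $0$ is $\mathcal Q/\mathcal Q_\Gamma$. Extend the function $q\mapsto\Psi(q(0)\Gamma)$ from this fibre to some $\tilde\Psi\in C(\tilde G/\tilde\Gamma)$. Since $p_n(0)$ is the identity, $\tilde\Psi(\phi_n(k)\tilde\Gamma)=\Psi(e^{kX_n}\Gamma)$ for $k\in\Z$. Let $\psi\ge0$ be continuous on $\R/\Z$, with integral $1$ and support near $0$. If the support is small enough, then
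$$
\int f_n(y)\,\psi(M_ny)\,\tilde\Psi(\phi_n(M_ny)\tilde\Gamma)\,dy
$$
is as close as we wish to the average in \eqref{disc} for all large $n$. We take for $\Phi$ the real or the imaginary part of $\psi\tilde\Psi$.
\end{proof}

Let $\mathcal H$ be the ultrapower of real $L^2(\R)$. This is the Hilbert space of bounded sequences in $L^2$, with the product $\lim_\U\int f_ng_n$, modulo null sequences. Let $\A_r\subset\mathcal H$ be the set of sequences
$$
\Phi(y,\theta_n^P(y)),\qquad\Phi\in C_c(\R\times G/\Gamma),
$$
where $G/\Gamma$ has step at most $r$ and $P$ is a formal phase of degree at most $s$. Taking direct sums and then passing to $\langle P\rangle$, we can represent finitely many elements of $\A_r$ with one full phase. So $\A_r$ is an algebra. For a full phase, the norm in $\mathcal H$ is $\|\Phi\|_{L^2}$, by Lemma \ref{equi}. We denote by $\Pi_r$ the orthogonal projection on $\overline{\A_r}$.

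Suppose that $|f_n|\le\zeta\in C_c(\R)$. Truncation at the levels $\pm\zeta$ is a $1$-Lipschitz map of $\mathcal H$ that fixes $f$ and preserves $\A_r$. Hence it fixes $\Pi_rf$. Therefore \emph{$\Pi_rf$ has a representative bounded by $\zeta$, and it is a limit of elements of $\A_r$ bounded by $\zeta$}. We always use such representatives.

\begin{prop}\label{inert}
If $f=(f_n)$ is tame and orthogonal to $\A_\rho$, then $\lim_\U\|f_n\|_*=0$.
\end{prop}

\begin{proof}
{\bf The case $f\perp\A_s$.} Let $\zeta\in C_c(\R)$ be equal to $1$ on the supports of the $f_n$. By Lemma \ref{normal} with $D=1$, every sequence $\zeta(y)\Phi(e^{yY_n}\tilde\Gamma)$ as in Lemma \ref{inverse} coincides in $\mathcal H$ with an element of $\A_s$. Hence $\lim_\U\|f_n\|_{U^{s+1}}=0$, and Lemma \ref{vN} applies.

{\bf The general case.} Choose $j_n$, $\tau_n$ and functions $g^n_i$ that nearly attain $\|f_n\|_*$. Along $\U$, $j_n$ equals some $j$ and $\tau_n$ tends to some $\tau$. We can cut off the $g_i^n$ so that they are tame. It is therefore enough to show that
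$$
\Lambda(f^1,\dots,f^N)=\lim_\U\int_0^\tau\!\!\int_\R\prod_if^i_n(\varphi_i)\,dx\,dt
$$
vanishes when all the $f^i$ are tame and $f^j=f$. By the first case we may replace each $f^i$ by $\Pi_sf^i$. At the cost of an error $C\varepsilon$, we may then replace $\Pi_sf^i$ by an element $\Phi^i\in\A_s$ at distance at most $\varepsilon$. The bounds and supports of the $\Phi^i$ do not depend on $\varepsilon$, and neither does $C$. Represent all the $\Phi^i$ with one full phase $P$. By Lemma \ref{equi},
$$
\Lambda(\Phi^1,\dots,\Phi^N)=\int_0^\tau\!\!\int_\R\int\prod_i\Phi^i(\varphi_i,z_i)\,d\sigma_{\langle P^c\rangle}\,dx\,dt .
$$

Let $L=\exp(\gamma_{\rho+1}\g\otimes\R)$. By Lemma \ref{step}, $\sigma_{\langle P^c\rangle}$ is invariant under the action of $L$ on the $j$-th coordinate alone. So the integral does not change when $\Phi^j$ is replaced by its average $\Phi^\flat$ over the fibres of $G/\Gamma\to G/L\Gamma$. This average is an orthogonal projection of $\Phi^j$ in $L^2$, and it defines an element of $\A_\rho\subset\A_s$. Thus $\langle\Pi_sf,\Phi^\flat\rangle=\langle f,\Phi^\flat\rangle=0$, and
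$$
\|\Phi^\flat\|^2=\langle\Phi^j-\Pi_sf,\Phi^\flat\rangle\le\varepsilon\|\Phi^\flat\| .
$$
It follows that $|\Lambda(f^1,\dots,f^N)|\le C\varepsilon$ for every $\varepsilon>0$.
\end{proof}

\subsection{Proof of Theorem \ref{compact}}

Density in a space $C_c$ will refer to uniform convergence with supports in a fixed compact set.

\begin{proof}[Proof of Theorem \ref{compact}]
{\bf Choice of the scales.} Let $h_0$ range over a countable dense subset of $C_c(\R\times B)$, and let $a^n$ range over the given sequences. Each $\Pi_\rho h_0(\cdot,a^n)$ is the limit of a sequence of elements of $\A_\rho$. The coefficients of all the formal phases involved lie in a $\K$-subspace of $W$ of countably infinite dimension. We identify this subspace with $V$, which defines $\lambda_n$ on $V$ and hence $\theta_n$.

Each of these phases has the form $P=\sum y^kv_\alpha\otimes Y_{\alpha,k}$, a finite sum with $Y_{\alpha,k}\in\g$. For large $m$ all the $\exp(m!Y_{\alpha,k})$ lie in $\Gamma$. Then the homomorphism $X_{\alpha,k}\mapsto Y_{\alpha,k}$ induces a continuous map $Z\to G/\Gamma$ that sends $\theta_n$ to $\theta_n^P$. Consequently, $\Pi_\rho h_0(\cdot,a^n)$ belongs to the closure $\mathcal H_V$ of
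$$
\{\Phi(\cdot,\theta_n):\ \Phi\in C_c(\R\times Z)\}.
$$
We have $\mathcal H_V\subset\overline{\A_\rho}$, and Lemma \ref{equi} identifies $\mathcal H_V$ with $L^2(\R\times Z)$.

Multiplication by $\Phi(\cdot,\theta_n)$ is self-adjoint and preserves $\overline{\A_\rho}$, so it commutes with $\Pi_\rho$. It also preserves $\mathcal H_V$. Since sums of products $\Phi h_0$ are dense in $C_c(\R\times\Omega)$, we conclude that
\begin{equation}\label{inHV}
\Pi_\rho\,h(\cdot,\theta_n,a^n)\in\mathcal H_V\qquad\text{for all }h\in C_c(\R\times\Omega).
\end{equation}

{\bf The pattern.} The functional $h\mapsto\lim_\U\int h(y,\theta_n,a^n)\,dy$ is a Radon measure on $\R\times Z\times B$ with marginal $dy\,dz$. Let $\mu$ be its disintegration. Testing against $\Phi(\cdot,\theta_n)$ shows that the element \eqref{inHV} corresponds to $\bar h$. Let $(f_n)$ be a tame representative of it. Approximating $\bar h$ in $L^2$ by continuous functions with a common compact support, we get $\lim_\U\|f_n\|_{L^1}=\|\bar h\|_{L^1}$. Proposition \ref{inert}, applied to $h(\cdot,\theta_n,a^n)-f_n$, gives
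$$
\lim_\U\|h(\cdot,\theta_n,a^n)\|_*=\lim_\U\|f_n\|_*\le\|\bar h\|_{L^1}.
$$
Finally, choose a subsequence along which these limits are attained for a countable dense set of $h$, and along which $|\lambda_n(v)|\to\infty$ for each of the countably many $v\in V\setminus\{0\}$. By density, \eqref{pattern} holds along it for all $h$.
\end{proof}

\subsection{Proof of Theorems \ref{homog} and \ref{corrector}}

From here on limits are ordinary ones. For $\Psi\in C_b(\Sigma\times\Omega^N)$, let
$$
M_j\Psi(t,x,\omega)=\int\Psi(t,x,\cdot)\,d\nu^{j,\omega}_{t,x}.
$$
We also put $\omega^n_j(t,x)=(\theta_n(\varphi_j),a^n_j(\varphi_j))$ and $\boldsymbol\omega^n=(\omega^n_j)_{j\le N}$.

\begin{lemma}\label{aver}
The function $I_jM_j\Psi$ is continuous on $\Sigma\times\Omega$. If each $a^n_i$ has the pattern $\mu^i$, then $\Psi(\cdot,\boldsymbol\omega^n)\rightharpoonup\int\Psi\,d\nu_{t,x}$ weakly-*, and for every $t$,
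\begin{equation}\label{strong}
I_j\big(\Psi(\cdot,\boldsymbol\omega^n)\big)(t,x)-(I_jM_j\Psi)(t,x,\omega_j^n(t,x))\to0\qquad\text{in }L^1_{\rm loc}(dx).
\end{equation}
\end{lemma}

\begin{proof}
The assertions are local and stable under uniform approximation of $\Psi$. Since the $\varphi_i$ separate the points of $\Sigma$, we may assume that $\Psi=\prod_ih_i(\varphi_i,\omega_i)$, with $h_i\in C_c(\R\times\Omega)$ and $|h_i|\le1$. Let $\bar h_i$ be the average of $h_i$ for $\mu^i$. Choose $\Phi_i\in C_c(\R\times Z)$ with $|\Phi_i|\le1$ and $\|\bar h_i-\Phi_i\|_{L^1}\le\varepsilon$.

For the continuity and for \eqref{strong} we may omit the factor $h_j$, which comes out of both $I_j$ and $M_j$. Then
$$
M_j\Psi=\int\prod_{i\ne j}\bar h_i(\varphi_i,z_i)\,d\sigma_j^z .
$$
Put $\Psi'=\prod_{i\ne j}\Phi_i(\varphi_i,z_i)$. For $i\ne j$, the $i$-th marginal of $\sigma^z_j$ is $dz$, and $\varphi_i$ moves with speed $c_j-c_i\neq0$ along the $j$-th characteristics. Therefore
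\begin{equation}\label{unif}
\sup|I_jM_j\Psi-I_jM_j\Psi'|\le\sum_{i\ne j}\frac{\varepsilon}{|c_i-c_j|}.
\end{equation}
The function $M_j\Psi'$ is continuous by Lemma \ref{fibres}, so $I_jM_j\Psi$ is continuous.

By \eqref{pattern}, $\limsup_n\|h_i(\cdot,\theta_n,a^n_i)-\Phi_i(\cdot,\theta_n)\|_*\le\varepsilon$. Moreover,
$$
\|I_jf(t,\cdot)\|_{L^1}=\sup_{|g|\le1}\int_0^t\!\!\int_\R g(\varphi_j)\,f\,dx\,d\tau .
$$
Replacing the factors one at a time, we obtain
$$
\limsup_n\big\|I_j\big(\Psi(\cdot,\boldsymbol\omega^n)-\Psi'(\cdot,\boldsymbol\theta_n)\big)(t,\cdot)\big\|_{L^1}\le NT\varepsilon .
$$
Together with \eqref{unif}, and with \eqref{along} for $\Psi'$, this proves \eqref{strong}.

For the weak convergence we may include the test function in $\Psi$, so it suffices to consider integrals over $\Sigma$. Replacing all the $h_i$ by the $\Phi_i$ changes $\int_\Sigma\Psi(\cdot,\boldsymbol\omega^n)$ by at most $NT\varepsilon+o(1)$. It changes $\int_\Sigma\int\Psi\,d\nu_{t,x}$ by at most $NT\varepsilon$. For $\prod_i\Phi_i$ the convergence is in Lemma \ref{fibres}.
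\end{proof}

\begin{proof}[Proof of Theorems \ref{homog} and \ref{corrector}]
{\bf Existence and uniqueness.} The system \eqref{limit} reads
$$
U_j=a+I_jM_j\big(F_j(\mathbf U)\big).
$$
By Lemma \ref{aver}, the right side defines a map of $C_b(\Sigma\times\Omega;\R^d)^N$ into itself. Since $F$ is Lipschitz and $M_j$ is an average, this map is a contraction for the norm $\sup e^{-Ct}|U|$ when $C$ is large.

{\bf The corrector.} Evaluate the equation at $\omega=\omega_j^n(t,x)$ and use \eqref{strong} with $\Psi=F_j(\mathbf U)$. We get
$$
w^n_j=a_j^n(\varphi_j)+I_jF_j(w^n)+R^n_j,
$$
where $R^n$ is uniformly bounded and $R^n(t,\cdot)\to0$ in $L^1_{\rm loc}$ for every $t$. The function $u^n$ solves the same equation without remainder. Hence $e_n(t)=\int|u^n-w^n|(t,x)\,e^{-|x|}dx$ satisfies
$$
e_n(t)\le C\int_0^te_n(\tau)\,d\tau+C\int|R^n(t,x)|\,e^{-|x|}dx .
$$
By Gronwall's lemma and dominated convergence, $e_n(t)\to0$.

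{\bf Weak limits.} It follows that $\Theta(u^n)-\Theta(w^n)\to0$ in $L^1_{\rm loc}(\Sigma)$. Lemma \ref{aver} with $\Psi=\Theta(\mathbf U)$ now gives \eqref{weak}.
\end{proof}

\section{The converse problem}\label{sect-conv}

\subsection{Proof of Theorem \ref{realize}}

We produce the measures $\mu_{y,z}$ with a phase whose degree is too high to resonate.

\begin{proof}[Proof of Theorem \ref{realize}]
Let $f\in C_c(\R)$. In the integral that defines $\|f(y)e^{\mathrm iLy^{s+1}}\|_{U^{s+1}}$, the exponentials combine into $e^{\pm\mathrm iL(s+1)!\,k_1\cdots k_{s+1}}$. So this norm tends to zero as $|L|\to\infty$, by the Riemann--Lebesgue lemma. Using Lemma \ref{vN} and Fej\'er's theorem, we deduce that
\begin{equation}\label{noise}
\lim_{L\to\infty}\|f(y,Ly^{s+1})\|_*=0\qquad\text{if }f\in C_c(\R\times\R/\Z)\text{ and }\int_0^1f(y,\eta)\,d\eta\equiv0 .
\end{equation}

There is a Borel map $A:\R\times Z\times\R/\Z\to B$ such that $A(y,z,\cdot)$ has law $\mu_{y,z}$. Take continuous maps $A_k$ with values in $B$ that converge to $A$ in $L^1_{\rm loc}$. For $h\in C_c(\R\times\Omega)$ put
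$$
\bar h_k(y,z)=\int_0^1h(y,z,A_k(y,z,\eta))\,d\eta .
$$
Then $\bar h_k$ is continuous and $\bar h_k\to\bar h$ in $L^1$. Fix a countable dense family of functions $h$. By Lemma \ref{equi}, if $k_n\to\infty$ slowly enough, then $\|\bar h_{k_n}(\cdot,\theta_n)\|_{L^1}\to\|\bar h\|_{L^1}$ for all of them. Define
$$
a^n(y)=A_{k_n}\big(y,\theta_n(y),L_ny^{s+1}\big).
$$
By \eqref{noise} we can choose $L_n$ so that $\|h(\cdot,\theta_n,a^n)-\bar h_{k_n}(\cdot,\theta_n)\|_*\le1/n$ for the first $n$ members of the family. Then \eqref{pattern} holds for the family, and by density for all $h$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

\begin{proof}[Proof of Theorem \ref{sharp}]
For (a), apply Theorem \ref{compact} to the $2N$ sequences $a^n_j$, $\tilde a^n_j$, starting from an arbitrary subsequence. By \eqref{young}, and by \eqref{requiv} for the nilmanifolds $G_m/\Gamma_m$, the sequences $a_j^n$ and $\tilde a^n_j$ have the same pattern. The claim follows from \eqref{weak}. We now prove (b), writing $r=\rho$.

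{\bf A relation among the longest commutators.} Take a nonzero solution of \eqref{rho}, say with $b_1\ne0$. Write
$$
b_j=\sum_{\alpha_1,\dots,\alpha_r} b_{j,\alpha}\,\beta_{\alpha_1}\otimes\cdots\otimes\beta_{\alpha_r},\qquad b_{j,\alpha}\in\Q,
$$
where $\beta_1,\dots,\beta_p\in\K$ are independent over $\Q$. Let $w_l$ be the sequence $(n^l)_n$. Let $\g$ be the free nilpotent algebra of step $r$ with generators $Y_{l,i}$, $l\le r$, $i\le p$, and let $G/\Gamma$ be a corresponding nilmanifold. The formal phase
$$
P(y)=y\sum_{l,i}\beta_iw_l\otimes Y_{l,i}
$$
is full. Lemma \ref{equi} applies to $P$ and $P^c$ with ordinary limits. Put $\h=\langle P^c\rangle$.

We regard $\gamma_r\g$ as the space of Lie polynomials of degree $r$ in the free associative algebra. Let $\xi_j$ be the functional that takes the value $b_{j,\alpha}$ on the word $Y_{1,\alpha_1}Y_{2,\alpha_2}\cdots Y_{r,\alpha_r}$ and vanishes on all other words. It takes the same value on the bracket $[Y_{1,\alpha_1},[\dots,Y_{r,\alpha_r}]]$, so $\xi_1\ne0$ on $\gamma_r\g$.

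Let $S^1,\dots,S^r$ be generators \eqref{gens2} of $\h$, with functionals $\ell_l$ and exponents $\epsilon_l\in\{0,1\}$. By \eqref{rho},
$$
\sum_j\xi_j(S^1_j\cdots S^r_j)=\sum_j\sum_\alpha b_{j,\alpha}\prod_{l=1}^r\ell_l(c_j^{\epsilon_l}\beta_{\alpha_l}w_l)=0 .
$$
Hence $\xi=(\xi_j)_j$ vanishes on $\gamma_r\h$. As $\h$ is generated in degree one, $\gamma_r\h=\h\cap(\gamma_r\g)^N$.

{\bf Resonant profiles.} The central subgroup $\exp(\gamma_r\g\otimes\R)$ acts on $G/\Gamma$ through a torus $\mathcal T$. Let $\mathcal O$ be the support of $\sigma_\h$. Its translates by $\mathcal T^N$ are $H$-orbits, so they are equal or disjoint. The stabilizer of $\mathcal O$ in $\mathcal T^N$ is a closed subgroup with Lie algebra $\gamma_r\h\otimes\R$, and it has finitely many components. So a positive integer multiple of $\xi$ defines a character $\chi=\chi_1\otimes\cdots\otimes\chi_N$ of $\mathcal T^N$ that is trivial on the stabilizer. Moreover $\chi_1\ne1$.

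The formula $\Psi(v\mathbf z)=\chi(v)$, for $v\in\mathcal T^N$ and $\mathbf z\in\mathcal O$, therefore defines a continuous function on the compact set $\mathcal T^N\mathcal O$. Extending it continuously, we see that the functional
$$
\Psi\mapsto\iint\overline{\chi(v)}\,\Psi(v\mathbf z)\,dv\,d\sigma_\h(\mathbf z)
$$
is not zero. Thus it is nonzero on some product $\prod_j\Psi_j(z_j)$. Let $\Phi_j$ be the real or the imaginary part of $\int\overline{\chi_j(v)}\,\Psi_j(v\,\cdot)\,dv$, and take $v_0\in\mathcal T$ with $\chi_1(v_0)=-1$. For a suitable choice of the parts,
\begin{equation}\label{profiles}
m_0=\int\prod_j\Phi_j(z_j)\,d\sigma_\h\ne0,\qquad\Phi_1(v_0z)=-\Phi_1(z).
\end{equation}

{\bf The data.} Choose $\zeta_j\in C_c(\R)$, nonnegative and with disjoint supports, such that $\zeta_j(-c_jT/2)>0$. For a small $\varepsilon>0$ put
$$
a^n_j=\varepsilon\,\zeta_j\,\Phi_j(\theta_n^P),\qquad\tilde a^n=(-a^n_1,a^n_2,\dots,a^n_N).
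$$
We check that these data are $(r-1)$-equivalent. Let $G'/\Gamma'$ have step less than $r$, and let $Q_n$ and $h$ be as in \eqref{requiv}. Because the supports are disjoint, the integrand there has the form
$$
\Psi\big(y,e^{Q_n(y)}\Gamma',\theta^P_n(y)\big)-\Psi\big(y,e^{Q_n(y)}\Gamma',v_0\theta^P_n(y)\big),
$$
with $\Psi$ continuous and compactly supported.

Take any free ultrafilter, and $W$ as in Section \ref{sect-direct}. By Lemma \ref{normal}, after changing $\Psi$ we may replace $e^{Q_n}\Gamma'$ by $\theta^{P'}_n$ for some formal phase $P'$. The algebra $\h'=\langle(P',P)\rangle\subset\g'\oplus\g$ projects onto $\g$, and $\gamma_r\g'=0$. Hence $\gamma_r\h'=0\oplus\gamma_r\g$. So $\sigma_{\h'}$ is invariant under the action of $v_0$ on the second factor, and by Lemma \ref{equi} the integral tends to zero along the ultrafilter. Since the ultrafilter is arbitrary, \eqref{requiv} holds.

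{\bf The solutions.} Let $F_1(u)=u_1u_2\cdots u_N$ near the origin, extended to a bounded Lipschitz function, and let $F_j=0$ for $j\ge2$. For small $\varepsilon$,
$$
u^n_1=a_1^n(\varphi_1)\exp\Big(I_1\prod_{j\ge2}a^n_j(\varphi_j)\Big),\qquad\tilde u^n_1=-u^n_1 .
$$
By \eqref{profiles}, $\Phi_1$ has mean zero, so $a^n_1\rightharpoonup0$. Expanding the exponential and using Lemma \ref{equi}, we find that every weak limit point of $u_1^n$ equals
$$
\varepsilon^Nm_0\,I_1\Big(\prod_j\zeta_j(\varphi_j)\Big)+O(\varepsilon^{2N-1}).
$$
The product is nonnegative, and it is positive near $(T/2,0)$. So for small $\varepsilon$ no such limit point is zero. Since $u_1^n-\tilde u^n_1=2u_1^n$, the proof is complete.
\end{proof}

\end{document}
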